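\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\Ent}{\mathsf{H}}
\newcommand{\ct}{\mathrm{ct}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\Cov}{\mathrm{Cov}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Optimal estimates of covering type and minimal triangulations of lens spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Govc, Marzantowicz and Pave\v si\'c used cohomology classes of high category weight to bound the size of triangulations of spaces with finite fundamental group. We find the optimal form of such an estimate. If a mod $p$ class of degree $d$ of a finite group survives in $X$, then every simplicial complex homotopy equivalent to $X$ has at least $\big(1+\sqrt{1-p^{-2/(d-1)}}\big)^{(d-1)/2}$ vertices. For $\log d\ll\log p\ll d$ this is $\exp\big((1+o(1))\sqrt{\frac12 d\log p}\big)$, and we show that the constant $\frac12$ is best possible. We also prove that every $d$-dimensional lens space with fundamental group of prime order $p\le e^d$ has covering type $\exp(\Theta(\sqrt{d\log p}))$, and that almost all of them have triangulations of this size. For a product of $s$ such spaces the exponent is multiplied by $s$.
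\end{abstract}

\maketitle

\section{Introduction}

A finite simplicial complex \emph{triangulates} a space $X$ if its geometric realization is homeomorphic to $X$. We write $\Delta(X)$ for the least number of vertices of such a complex, and $\ct(X)$ for the least number of vertices of a complex that is merely homotopy equivalent to $X$. The latter is the \emph{covering type} of Karoubi and Weibel \cite{KW}, and $\Delta(X)\ge\ct(X)$.

The classical lower bounds come from cup products \cite{AM}, from the Lusternik--Schnirelmann category \cite{GMP1} and from systolic arguments \cite{ABHK}. In \cite{GMP2} Govc, Marzantowicz and Pave\v si\'c exploited torsion in the fundamental group. Classes pulled back from a finite group have maximal category weight, and this gave them estimates for many orbit spaces. Their basic example is a lens space of dimension $d$, for which they obtain $(d+1)(d+2)/2$ vertices.

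In the other direction, Adiprasito, Avvakumov and Karasev \cite{AAK} found subexponential triangulations of $\RR P^d$, which were improved in \cite{FPP}. Recently Frick, Hosseini, Myzelev, Narnapatti and Vasileuski \cite{FHMNV} proved that $\ct(\RR P^d)$ and $\Delta(\RR P^d)$ are $\exp(\Theta(\sqrt d))$. They also obtained the lower bound $\exp(\Omega(\sqrt d))$ for spherical space forms and other families. These bounds depend on the dimension alone. They do not tell us how many vertices the fundamental group itself costs, and this is the question that we address.

Our main result, Theorem \ref{thm:weighted}, says that if a mod $p$ class of degree $d$ of a finite group pulls back non-trivially to $X$, then
$$\ct(X)\ge\Big(1+\sqrt{1-p^{-2/(d-1)}}\Big)^{(d-1)/2}.$$
By Theorem \ref{thm:sharp} this is asymptotically optimal when $\log d\ll\log p\ll d$: the least covering type of such a space is
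$$\exp\Big((1+o(1))\sqrt{\tfrac12\,d\log p}\Big).$$
For lens spaces themselves we determine the exponent up to an absolute constant. If $L_1,\ldots,L_s$ are $d$-dimensional lens spaces with fundamental group of prime order $p\le e^d$, then
$$\log\ct(L_1\times\cdots\times L_s)=\Theta\big(s\sqrt{d\log p}\big),$$
and the same holds for $\Delta$ for almost all choices of each factor (Theorem \ref{thm:lens} and Corollary \ref{cor:products}). The lower bound of \cite{FHMNV} is of order $\sqrt{sd}$, so it is far from the truth when either $p$ or $s$ is large.

We take from \cite{FHMNV} the idea of doing Morse theory with an entropy on a simplex of probability measures, and of bounding the indices by a trace. Their argument keeps the group action free. Ours allows isotropy, and gives a precise trade-off between its order and the dimension (Theorem \ref{thm:compression}). For this we work with measures on edges, and use a spectral gap condition to control their mutual information. Our triangulations build on the polytopes of \cite{AAK} and on the Hanner polytopes of \cite{FLM}; a related recursion with cographs is used for $\RR P^d$ in \cite{FHMNV}.

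{\bf Outline.} Section \ref{sec:prelim} recalls what we need about covers, equivariant Morse theory and clique complexes. Section \ref{sec:estimates} contains the general lower bounds, and Section \ref{sec:sharp} the random construction which shows that the main one is optimal. In Section \ref{sec:spaces} we treat lens spaces, their products, flag manifolds, orbit spaces of acyclic spaces and projective unitary groups.

\section{Covering type and equivariant Morse theory}\label{sec:prelim}

Throughout, $G$ is a finite group, $p$ is a prime and logarithms are natural. The space $X$ is connected and has the homotopy type of a finite complex.

\subsection{Covers and separated actions}\label{subsec:covers}
By a \emph{$G$-cover} we mean a principal $G$-bundle, not necessarily connected. A $G$-cover $\widetilde X\to X$ has a classifying map $X\to BG$, and the non-zero classes pulled back along it have strict category weight equal to their degree \cite{Rudyak}. Covers can be pulled back along homotopy equivalences. So when we estimate $\ct(X)$ we may replace $X$ by a simplicial complex with $\ct(X)$ vertices.

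Call a simplicial $G$-action \emph{separated} if $v$ and $gv$ are at distance at least three in the $1$-skeleton, for every vertex $v$ and every $g\ne1$. The action on a $G$-cover of a simplicial complex is separated. Conversely, under a separated action a simplex is determined by one of its vertices and the orbits of the others. Hence the orbit space is a simplicial complex whose vertices are the vertex orbits, and the projection is a $G$-cover.

\subsection{Morse theory}
For free actions the following lemma is also used in \cite{FHMNV}.

\begin{lemma}\label{lem:morse}
Let $G$ act affinely on a finite-dimensional real affine space. Let $F$ be a smooth invariant function with compact superlevel sets on an invariant open subset $\Omega$. Assume that at every point the Hessian of $F$ is negative definite on a subspace of codimension at most $q$. Then every compact invariant subset of $\Omega$ admits a $G$-map to a finite $G$-simplicial complex of dimension at most $q$, each of whose isotropy groups fixes a point of $\Omega$.
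\end{lemma}
\begin{proof}
Choose a regular value $c$ such that $F>c$ on the given set, and let $W=\{F\ge c\}$. The condition on the Hessian survives $C^2$-small perturbations on $W$. By Wasserman's density and handle theorems \cite[\S4]{Wasserman} we may assume that $F$ is an invariant Morse function on $W$. Then $W$ is $G$-homotopy equivalent to a space built from finitely many cells $G\times_A D$, where $D$ is the unit disc of an $A$-representation of dimension at most $q$. Triangulate the discs equivariantly and replace the attaching maps by equivariant simplicial approximations. The resulting complex is $G$-homotopy equivalent to $W$, so its isotropy groups fix points of $W$.
\end{proof}

\subsection{Clique complexes}
The next fact is known; see Meshulam \cite{Meshulam} and Kahle \cite{Kahle}.

\begin{lemma}\label{lem:clique}
Let $j\ge-1$. If every set of at most $2j+2$ vertices of a non-empty finite graph lies in the closed neighbourhood of some vertex, then the clique complex of the graph is $j$-connected.
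\end{lemma}
\begin{proof}
We use induction on $j$, the case $j=-1$ being trivial. Cover the complex by the closed stars of its vertices. For $2\le t\le j+2$, an intersection of $t$ stars is the clique complex of a non-empty graph. That graph satisfies the hypothesis for sets of size $2j+2-t\ge2(j-t+1)+2$, so the intersection is $(j-t+1)$-connected. The nerve has a complete $(j+1)$-skeleton and is therefore $j$-connected. The connectivity version of the nerve theorem \cite[Theorem 10.6]{Bjorner} completes the proof.
\end{proof}

\section{Entropy estimates}\label{sec:estimates}

For an integer $q\ge1$ and a real number $h>1$ put
$$\Lambda(q,h):=\Big(1+\sqrt{1-h^{-2/q}}\Big)^{q/2}.$$
We have $1-e^{-x}\ge(1-e^{-1})\min\{1,x\}$ for $x\ge0$, and $\log(1+\rho)\ge\rho\log2$ for $0\le\rho\le1$. Therefore
\begin{equation}\label{eq:Lambda}
\log\Lambda(q,h)\ge\tfrac14\min\big\{q,\sqrt{2q\log h}\big\}.
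\end{equation}
Moreover $\log\Lambda(q,h)=(1+o(1))\sqrt{\frac12q\log h}$ when $\log h=o(q)$.

Let $K$ be a simplicial complex with $N$ vertices and $\widetilde K\to K$ a $G$-cover. Let $V$ be the vertex set of $\widetilde K$, let $B_u$ be the closed neighbourhood of $u\in V$, and put $\EE=\{(u,v)\mid v\in B_u\}$. Denote by $\PP$ the polytope of symmetric probability measures $\pi$ on $\EE$. We write $\mu_u=\sum_v\pi_{uv}$ for the marginal of $\pi$ and $\Ent$ for Shannon entropy.

\begin{lemma}\label{lem:entropy}
Every $\pi\in\PP$ satisfies $\Ent(\pi)\le\Ent(\mu)+\log N$. If $\pi$ is fixed by a subgroup $A\le G$, then $\log|A|\le2\Ent(\mu)-\Ent(\pi)$.
\end{lemma}
\begin{proof}
The action is separated, so $|B_u|\le N$, which gives the first claim. For the same reason the translates of $B_u$ are disjoint, so $\mu(B_u)\le1/|A|$ if $A$ fixes $\pi$. By Jensen's inequality
$$2\Ent(\mu)-\Ent(\pi)=\sum_{\EE}\pi_{uv}\log\frac{\pi_{uv}}{\mu_u\mu_v}\ge-\log\sum_u\mu_u\,\mu(B_u)\ge\log|A|.\qedhere$$
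\end{proof}

All our lower bounds rest on the following geometric theorem.

\begin{theorem}\label{thm:compression}
If $N<\Lambda(q,h)$, then $\widetilde K$ admits a $G$-map to a finite $G$-simplicial complex of dimension at most $q$ whose isotropy groups all have order less than $h$.
\end{theorem}
\begin{proof}
We may assume $G\ne1$. The hypothesis allows us to choose $0<\rho<1$ and $\eps>0$ with
\begin{equation}\label{eq:rho}
\log N+2\eps\le\tfrac q2\log(1+\rho),\qquad-\tfrac q2\log(1-\rho^2)+2\eps\le\log h.
\end{equation}
Put $\nu_v=(1-\delta)\mu_v+\delta/|V|$. For small $\delta>0$ we have $\Ent(\mu)\le\Ent(\nu)<\Ent(\mu)+\eps$ throughout $\PP$. Define functions on $\PP$ by
$$T=1-e^{-2\Ent(\nu)/q}\in(0,1),\qquad\psi=\frac q2\log\frac{1+T}{1-T},\qquad J=\Ent(\pi)-\psi+2\eps,$$
and note that
\begin{equation}\label{eq:psi}
\psi-\Ent(\nu)=\tfrac q2\log(1+T),\qquad2\Ent(\nu)-\psi=-\tfrac q2\log(1-T^2).
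\end{equation}
For $f\in\RR^V$ let $\bar f=\sum\mu_vf_v$ and $\Cov_\pi(f)=\sum\pi_{uv}f_uf_v-\bar f^2$. Then
$$M(f)=T\,\Var_\nu(f)-(1-\delta)^2\,\Cov_\pi(f)$$
is a quadratic form on $\RR^V$ modulo the constants. Let $\Omega$ be the set of $\pi$ in the relative interior of $\PP$ for which $J>0$ and $M$ is positive definite. On $\Omega$ consider the invariant function
$$F=\log J+\log\det M+\sum_{\EE}\log\pi_{uv},$$
where the determinant is taken with respect to the standard inner product. Each term is bounded above, and at least one tends to $-\infty$ at each frontier point of $\Omega$. So the superlevel sets of $F$ are compact. By Lemma \ref{lem:morse} it suffices to establish three claims.

\emph{There is a $G$-map $\widetilde K\to\Omega$.} View $x\in\widetilde K$ as a probability measure on a simplex, so that $\pi=x\otimes x\in\PP$. At this point $\Cov_\pi=0$, hence $M$ is positive definite. Also $\Ent(\pi)=2\Ent(\mu)>2\Ent(\nu)-2\eps$, hence $J>0$ by \eqref{eq:psi}. Since $\widetilde K$ is compact, mixing $x\otimes x$ with a small fixed multiple of the uniform measure on $\EE$ gives the required map.

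\emph{The isotropy groups of $\Omega$ have order less than $h$.} If $J>0$, then \eqref{eq:psi} and Lemma \ref{lem:entropy} give
$$\tfrac q2\log(1+T)<\Ent(\pi)+2\eps-\Ent(\nu)\le\log N+2\eps,$$
so $T<\rho$ by \eqref{eq:rho}. If $A$ fixes $\pi$, it follows that
$$\log|A|\le2\Ent(\nu)-\Ent(\pi)<-\tfrac q2\log(1-T^2)+2\eps<\log h.$$

\emph{The Hessian of $F$ is negative definite on a subspace of codimension at most $q$.} Let $\xi$ be a tangent vector at $\pi\in\Omega$, and let dots denote derivatives along the line $\pi+t\xi$. Put $\zeta=\dot\nu$ and $\|\zeta\|^2=\sum\zeta_v^2/\nu_v$. We impose one linear condition on $\xi$, namely that the derivative of $\Ent(\nu)$ vanishes. Then $\dot T=0$ and $\ddot T=-\frac2q(1-T)\|\zeta\|^2$, whence
$$\ddot J=-\sum_\EE\frac{\xi_{uv}^2}{\pi_{uv}}+\frac{2}{1+T}\|\zeta\|^2.$$
Take $f_v=\zeta_v/\nu_v$, so that $\Var_\nu(f)=\|\zeta\|^2$, and put $\phi_{uv}=(1-\delta)(f_u+f_v-2\bar f)$. Since $\xi$ is symmetric and has sum zero, $\sum\xi_{uv}\phi_{uv}=2\|\zeta\|^2$. Since $(1-\delta)\mu\le\nu$ and $M(f)\ge0$,
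$$\sum\pi_{uv}\phi_{uv}^2=2(1-\delta)^2\big(\Var_\mu(f)+\Cov_\pi(f)\big)\le2(1+T)\|\zeta\|^2.$$
By the Cauchy--Schwarz inequality $\sum\xi_{uv}^2/\pi_{uv}\ge2\|\zeta\|^2/(1+T)$. Thus $\ddot J\le0$, and $\log J$ has non-positive second derivative.

Next, for any $f$, writing $\zeta(f)=\sum\zeta_vf_v$, we have
$$\ddot M(f)=2(1-T)\Big(\zeta(f)^2-\frac1q\|\zeta\|^2\,\Var_\nu(f)\Big).$$
Let $(f^i)$ be an $M$-orthonormal basis at the point $\pi$, and put $\tau=\sum_i\Var_\nu(f^i)$. As $\log\det$ is concave, the second derivative of $\log\det M$ is at most
\begin{equation}\label{eq:logdet}
\sum_i\ddot M(f^i)=2(1-T)\Big(\sum_i\zeta(f^i)^2-\frac\tau q\|\zeta\|^2\Big).
\end{equation}
On the space of vectors $\zeta$ with sum zero, normed by $\|\cdot\|$, the form $\zeta(f)^2$ has trace $\Var_\nu(f)$. So the positive semidefinite form $\sum_i\zeta(f^i)^2$ has trace $\tau$, and at most $q-1$ of its eigenvalues exceed $\tau/q$. After at most $q-1$ further linear conditions on $\xi$, the expression \eqref{eq:logdet} is non-positive. The last term of $F$ has negative definite Hessian, which proves the claim.
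\end{proof}

\begin{remark}
The choice of $T$ and $J$ is guided by a Gaussian model. Take two conditionally independent noisy observations of a Gaussian vector in $\RR^q$, with correlation $T$. Each carries information $-\frac q2\log(1-T)$ about the vector and $-\frac q2\log(1-T^2)$ about the other observation. Section \ref{sec:sharp} turns this model into a construction.
\end{remark}

We can now prove the weighted estimate.

\begin{theorem}\label{thm:weighted}
Let $d\ge2$, and suppose that some map $X\to BG$ induces a non-zero homomorphism $H^d(BG;\ZZ_p)\to H^d(X;\ZZ_p)$. Then
$$\Delta(X)\ge\ct(X)\ge\Lambda(d-1,p)=\Big(1+\sqrt{1-p^{-2/(d-1)}}\Big)^{(d-1)/2}.$$
\end{theorem}
\begin{proof}
Suppose that $K\simeq X$ has fewer vertices. Let $\widetilde K$ be the corresponding $G$-cover and $P$ a Sylow $p$-subgroup of $G$. Theorem \ref{thm:compression} gives a $G$-map $\widetilde K\to Y$, where $\dim Y\le d-1$ and all isotropy groups have order less than $p$. Thus $P$ acts freely on $Y$, and the map $\widetilde K/P\to BG$ factors up to homotopy through $Y/P$. It is therefore zero on $H^d$. But the covering $\widetilde K/P\to K$ has degree prime to $p$, so it is injective on mod $p$ cohomology. This is a contradiction.
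\end{proof}

\begin{example}
For a lens space of dimension $101$ the estimate of \cite{GMP2} is $5253$ vertices. If the order of its fundamental group has a prime factor above $10^6$, Theorem \ref{thm:weighted} gives more than $4\cdot10^8$.
\end{example}

To detect the rank of the group we must allow isotropy to occur, and then remove it at a small cost in dimension. Let $E=\ZZ_p^s$, let $S_1,\ldots,S_s$ be finite free $\ZZ_p$-CW complexes of dimension at most $m$, where $m\ge1$, and let $E$ act coordinatewise on $S=S_1\times\cdots\times S_s$.

\begin{lemma}\label{lem:pivot}
Let $Y$ be a finite $E$-simplicial complex of dimension at most $q$ whose isotropy groups have order less than $p^r$. Then $Y\times S$ admits an $E$-map to a free $E$-CW complex of dimension at most $q+(r-1)m$.
\end{lemma}
\begin{proof}
For a subgroup $A\le E$ let $I(A)$ be the set of positions that occur as the first non-zero coordinate of an element of $A$. By Gaussian elimination $|I(A)|$ is the rank of $A$. Clearly $I(A)$ increases with $A$, and $A$ acts freely on $\prod_{i\in I(A)}S_i$.

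After subdividing, we may assume that the stabilizer $E_\sigma$ of each simplex $\sigma$ of $Y$ fixes it pointwise. Then $\sigma\subset\sigma'$ implies $I(E_{\sigma'})\subset I(E_\sigma)$. A point $y\in Y$ lies in a unique open simplex $\sigma_0\subset\cdots\subset\sigma_k$ of the barycentric subdivision, and we put $I(y)=I(E_{\sigma_0})$. On the boundary of that simplex $I(y)$ can only shrink.

Let $Z$ be the quotient of $Y\times S$ in which $(y,x)$ is identified with $(y,x')$ whenever $x_i=x_i'$ for all $i\in I(y)$. This is the homotopy colimit of the spaces $\prod_{i\in I(E_\sigma)}S_i$ along the coordinate projections. Its cells are products of an open simplex as above with a cell of $\prod_{i\in I(E_{\sigma_0})}S_i$, so they have dimension at most $q+(r-1)m$. An element that preserves such a cell lies in $E_{\sigma_0}$ and preserves the second factor. Hence it is trivial.
\end{proof}

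\begin{theorem}\label{thm:rank}
Let $\widetilde X\to X$ be a $G$-cover, with $E\le G$ and $S$ as above. Suppose that $d\ge2$ and that the classifying map of $(\widetilde X\times S)/E$ is non-zero on $H^d(BE;\ZZ_p)$. Then $\ct(X)\ge\Lambda(q,p^r)$ for all positive integers $q,r$ with $q+(r-1)m<d$. In particular
$$\log\ct(X)\ge\frac d{12}\min\Big\{1,\sqrt{\frac{\log p}m}\Big\}.$$
\end{theorem}
\begin{proof}
If $\ct(X)<\Lambda(q,p^r)$, then Theorem \ref{thm:compression} and Lemma \ref{lem:pivot} give an $E$-map from $\widetilde X\times S$ to a free $E$-complex of dimension less than $d$. This contradicts the hypothesis. For the last statement take $q=\lfloor d/2\rfloor\ge d/3$ and $r=\lceil d/2m\rceil$, and use \eqref{eq:Lambda}.
\end{proof}

The hypothesis holds, for instance, if $G=E$, the cover is induced by a map $X\to S/E$, and $H^d(BE;\ZZ_p)\to H^d(X;\ZZ_p)$ is non-zero. Indeed, the projection $(\widetilde X\times S)/E\to X$ then has a section.

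\section{Sharpness of the weighted estimate}\label{sec:sharp}

Let $N(d,p)$ be the least covering type of a space that satisfies the hypothesis of Theorem \ref{thm:weighted} for some finite group $G$.

\begin{theorem}\label{thm:sharp}
If $d\to\infty$, $\log p/\log d\to\infty$ and $\log p/d\to0$, then
$$\log N(d,p)=(1+o(1))\sqrt{\tfrac12\,d\log p}.$$
The upper bound is attained with $G=\ZZ_p$.
\end{theorem}
\begin{proof}
The lower bound is Theorem \ref{thm:weighted}. For the upper bound we construct a separated $\ZZ_p$-complex with few vertex orbits that receives an equivariant map from a free sphere $S^d$. Increasing $d$ by one if necessary, we assume that it is odd. Fix $0<\eps<1/20$, assume throughout that $d$ is large, and put
$$k=\lceil(1+\eps)d/2\rceil,\qquad R^4=4(1+8\eps)\,k\log p.$$
Thus $\log p=o(R^2)$ and $R^2=o(k)$. We write $\chi(a)=e^{2\pi ia/p}$, and use the real inner product on $\CC^k$.

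\emph{Step 1: an equivariant map with well separated orbits.} As in Alon and Roichman \cite{AR}, Hoeffding's inequality and a union bound give $a_1,\ldots,a_k\in\ZZ_p$ with
$$\Big|\sum_i\chi(ga_i)\Big|\le\eps^3k/4\qquad\text{for all }g\ne0.$$
Let $g$ act on $\CC^k$ by multiplying the $i$-th coordinate by $\chi(ga_i)$.

Equivariant maps $S^d\to\CC^k$ are sections of a vector bundle over a $d$-manifold. A generic section has fewer than $(d+1)/2$ vanishing coordinates at each point, and hence at least $\eps k/2$ non-zero ones. By compactness we can rescale it so that at each point at least $\eps k/2$ coordinates have modulus at least $1$. Now retract each coordinate radially onto the unit disc, and normalize the resulting vector to length $R$. We obtain an equivariant map $\Phi\colon S^d\to\CC^k$ such that every $\theta$ in its image has $\|\theta\|=R$ and $w_i:=|\theta_i|^2/R^2\le2/(\eps k)$.

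For such $\theta$ put $c_g=\langle\theta,g\theta\rangle/R^2=\sum_iw_i\,\mathrm{Re}\,\chi(ga_i)$, and let $C=\{g\mid c_g\ge\eps\}$. By the Cauchy--Schwarz inequality
$$\eps^2|C|^2\le\sum_iw_i^2\cdot\sum_i\Big|\sum_{g\in C}\chi(ga_i)\Big|^2\le\frac2\eps\Big(|C|+\frac{\eps^3}4|C|^2\Big),$$
so $|C|\le s:=\lceil4/\eps^3\rceil$. Put $\gamma=1/(2s^2)$, which is less than $\eps$. Then $c_g\le1-\gamma$ for every $g\ne0$. Otherwise the inequality $1-c_{jg}\le j^2(1-c_g)$ would put the $s+1$ distinct elements $0,g,\ldots,sg$ into $C$.

\emph{Step 2: a graph.} Let $\tau=(1-\gamma/2)R^2$. For $v,w\in\CC^k$ write $v\sim w$ if
$$\langle v,w\rangle\ge\tau>\langle v,gw\rangle\qquad\text{for all }g\ne0.$$
This relation is symmetric and invariant. For $g\ne0$ we cannot have both $v\sim w$ and $v\sim gw$. Nor can we have $v\sim gv$, because $\langle v,v\rangle\ge\langle v,gv\rangle$.

Let $\Gamma_\theta$ be the standard Gaussian measure on $\RR^{2k}=\CC^k$ centred at $\theta$, and put
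$$A_\theta=\big\{v\ \big|\ \|v\|^2\le2(1+\eps)k,\ \ |\langle v-\theta,g\theta\rangle|\le\gamma R^2/8\text{ for all }g\big\}.$$
The second condition fails with $\Gamma_\theta$-probability at most $2p\,e^{-\gamma^2R^2/128}=o(1)$. The first fails with probability $o(1)$, since $R^2=o(k)$. Hence $\Gamma_\theta(A_\theta)\ge3/4$.

Fix $v\in A_\theta$ and let $w$ have law $\Gamma_\theta$. Then $\langle v,gw\rangle$ is normal with variance $\|v\|^2$, and its mean is within $\gamma R^2/8$ of $c_gR^2$. A deviation of $tR^2$ to a given side has probability at most $p^{-t^2(1+8\eps)/(1+\eps)}$. For $v\sim w$ to fail we need a deviation with $t\ge3\gamma/8$ for some $g\in C$, or with $t\ge1-2\eps$ for some $g\notin C$. As $(1-2\eps)^2(1+8\eps)\ge(1+\eps)^2$, we get
$$\Gamma_\theta\{w\mid v\not\sim w\}\le s\,p^{-\gamma^2/8}+p^{-\eps}\le d^{-2}.$$
The last inequality uses $\log p/\log d\to\infty$.

Say that $v$ is \emph{near} $\theta$ if $v\in A_{\theta'}$ for some $\theta'\in\Phi(S^d)$ with $\|\theta-\theta'\|\le3d^{-2}$. The measures $\Gamma_\theta$ and $\Gamma_{\theta'}$ then differ by at most $3d^{-2}$ in total variation. So, given at most $2d$ points near $\theta$, the set of $w\in A_\theta$ related to all of them has $\Gamma_\theta$-measure at least $3/4-8/d\ge1/2$. On $A_\theta$ we have
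$$\frac{d\Gamma_0}{d\Gamma_\theta}(w)=e^{R^2/2-\langle w,\theta\rangle}\ge e^{-(1+\eps)R^2/2}.$$
Therefore that set has $\Gamma_0$-measure at least $\alpha:=\frac12e^{-(1+\eps)R^2/2}$.

\emph{Step 3: sampling.} Choose independent points $v_1,\ldots,v_N$ with law $\Gamma_0$, where $N=\lceil d^3/\alpha\rceil$. Almost surely the $pN$ points $gv_i$ are distinct. Let $\widetilde K$ be the clique complex of $\sim$ on these points. By Step 2 the action on $\widetilde K$ is separated.

Take an invariant $d^{-2}$-net $\Theta\subset\Phi(S^d)$ with $|\Theta|\le p(3Rd^2)^{2k}\le e^{d^2}$. We claim that with positive probability the following holds:
\begin{quote}
$(*)$ for every $\theta\in\Theta$, any set of at most $2d$ vertices near $\theta$ has a common neighbour in $A_\theta$.
\end{quote}
Fix $\theta$ and the labels $(g,i)$ of at most $2d$ vertices, and condition on their positions. If they are all near $\theta$, each of the remaining sample points is a suitable neighbour with probability at least $\alpha$, independently. So $(*)$ fails with probability at most $e^{d^2}(pN+1)^{2d}e^{-\alpha(N-2d)}$. This is less than $1$ because $\log(pN)=o(d)$. Fix a sample satisfying $(*)$.

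\emph{Step 4: the map from the sphere.} Choose an invariant triangulation of $S^d$ such that $\Phi$ varies by at most $d^{-2}$ on each simplex. Assign to each of its vertices $x$, equivariantly, a point $\theta_x\in\Theta$ within $d^{-2}$ of $\Phi(x)$. For a simplex $\sigma$ let $\widetilde K_\sigma$ be the full subcomplex of $\widetilde K$ on the vertices lying in $\bigcup_{x\in\sigma}A_{\theta_x}$. All these vertices are near $\theta_x$ for every $x\in\sigma$. By $(*)$ and Lemma \ref{lem:clique}, $\widetilde K_\sigma$ is $(d-1)$-connected.

The assignment $\sigma\mapsto\widetilde K_\sigma$ is monotone and equivariant. Extending over one orbit of simplices at a time, we obtain an equivariant map $S^d\to\widetilde K$. So the classifying map of the lens space $S^d/\ZZ_p$ factors through a component of the simplicial complex $\widetilde K/\ZZ_p$. That component satisfies the hypothesis of Theorem \ref{thm:weighted} in every degree up to $d$. It has at most $N$ vertices, and
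$$\log N=(1+\eps)R^2/2+O(\log d)=(1+O(\eps))\sqrt{\tfrac12\,d\log p}.$$
As $\eps$ was arbitrary, the theorem follows.
\end{proof}

\section{Covering type of spaces with finite fundamental group}\label{sec:spaces}

\subsection{Lens spaces}
Let $d=2n-1\ge3$, and let $a_1,\ldots,a_n$ be non-zero residues modulo $p$. The lens space $L(p;a_1,\ldots,a_n)$ is the quotient of $S^d\subset\CC^n$ by the action in which $g\in\ZZ_p$ multiplies the $i$-th coordinate by $\chi(ga_i)$. Two such spaces are homotopy equivalent if the products of their weights agree modulo $p$ \cite[\S29]{Cohen}.

The complexes of Section \ref{sec:sharp} need not be manifolds, so we triangulate lens spaces by another method. All polytopes below are invariant and contain the origin in their interior. Call a polytope $P$ \emph{separated} if the following holds for all vertices $v,w$, equal or not: if $w$ lies in a proper face with $v$ and also in a proper face with $gv$, then $g=0$.

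The vertices of a proper face of a separated polytope lie in different orbits. So an ordering of the orbits determines an invariant pulling triangulation of $\partial P$ without new vertices, and the action on it is separated. As in \cite{AAK}, the quotient triangulates the lens space.

We first treat a block of $j\le k:=\lceil\log_2p\rceil$ coordinates. A \emph{profile} is a vector $b$ of $j$ non-negative integers with sum $16k$. There are at most $\binom{17k}k\le47^k$ profiles. Let $\|x\|_{\RR/\ZZ}$ be the distance from $x$ to the nearest integer. Call $(a_1,\ldots,a_j)$ \emph{generic} if there are no profile $b$ and $g\ne0$ such that
\begin{equation}\label{eq:generic}
\|ga_i/p\|_{\RR/\ZZ}\le4\cdot2^{-b_i}\qquad\text{for all }i.
\end{equation}
A single weight is always generic. For independent uniformly random non-zero weights, the $i$-th inequality has probability at most $16\cdot2^{-b_i}$. So a random block fails to be generic with probability at most $2^k\,47^k\,16^k\,2^{-16k}\le8^{-k}$.

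\begin{lemma}\label{lem:block}
If $(a_1,\ldots,a_j)$ is generic, then $\CC^j$ contains a separated polytope with at most $2^{26k}$ vertices.
\end{lemma}
\begin{proof}
Let $U$ consist of the points $\big((1-2^{-b_i})\omega_i\big)_i$, where $b$ is a profile and $\omega_i$ is a $2^{b_i+3}$-th root of unity. Let $P$ be the convex hull of $\bigcup_ggU$. It has at most $2^k47^k2^{19k}\le2^{26k}$ vertices. It contains a regular polygon in each coordinate plane, so the origin is an interior point. The profile of a vertex is determined by the moduli of its coordinates.

Fix $z\ne0$ and $g$. The maximum of $\langle z,\cdot\rangle$ over the points of $gU$ with profile $b$ is $\sum_i|z_i|u_i(b_i)$, where $u_i(t)=(1-2^{-t})\cos\vartheta$ for some angle $|\vartheta|\le\pi2^{-t-3}$. Thus $0\le1-2^{-t}-u_i(t)\le2^{-t}/12$, and
$$\tfrac{11}{24}2^{-t}\le u_i(t+1)-u_i(t)\le\tfrac{14}{24}2^{-t}.$$
Suppose that a vertex with profile $b$ maximizes $\langle z,\cdot\rangle$ on $P$, and that $b_l\ge1$. Moving one unit from $b_l$ to $b_i$ cannot increase the value, so
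\begin{equation}\label{eq:exchange}
|z_i|2^{-b_i}\le3|z_l|2^{-b_l}\qquad\text{for all }i.
\end{equation}
In particular $z_l\ne0$, and the argument of the $l$-th coordinate of the vertex is within $\pi2^{-b_l-3}$ of that of $z_l$.

Let $b'$ be the profile of another maximizing vertex. If $b_l\ge b'_l+3$, choose $i$ with $b_i'\ge b_i+1$. Multiplying \eqref{eq:exchange} by the corresponding inequality for $b'$, with $i$ and $l$ interchanged, gives $16\le9$. Hence $|b_l-b'_l|\le2$ for all $l$.

It follows that if $w$ has profile $b$ and lies in a proper face with $v$, then for $b_l\ge3$ the coordinates $w_l$ and $v_l$ are non-zero and their arguments differ by at most $\pi2^{-b_l}$. If the same holds for $gv$, then $\|ga_l/p\|_{\RR/\ZZ}\le2^{-b_l}$ whenever $b_l\ge3$. For $b_l\le2$ the inequality in \eqref{eq:generic} is automatic. By genericity $g=0$.
\end{proof}

To combine blocks we alternate products and free sums, as for the Hanner polytopes in \cite{FLM}.

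\begin{lemma}\label{lem:glue}
Suppose that a representation of $\ZZ_p$ is the direct sum of $m$ invariant subspaces, each containing a separated polytope with at most $M$ vertices. Then it contains a separated polytope with at most $(4M)^{4\sqrt m}$ vertices.
\end{lemma}
\begin{proof}
Let $P,Q$ be polytopes in the same space. Say that vertices $w\in P$ and $v\in Q$ are \emph{aligned} if some non-zero linear functional attains its maximum on $P$ at $w$ and its maximum on $Q$ at $v$. Call the pair $(P,Q)$ \emph{linked} if $w$ can be aligned with both $v$ and $gv$ only when $g=0$. This condition is symmetric in $P$ and $Q$. If $P$ is separated, then $(P,P)$ is linked.

Let $(P_1,Q_1)$ and $(P_2,Q_2)$ be linked pairs in two representations, and let $P_1\oplus P_2$ be the convex hull of $P_1\cup P_2$ in their direct sum. Then $(P_1\oplus P_2,\,Q_1\times Q_2)$ is linked. Indeed, a vertex $w$ of the first polytope lies in, say, $P_1$. A non-zero functional maximized at $w$ is non-zero on the first summand. So if $w$ is aligned with $(v_1,v_2)$, then it is aligned with $v_1$ for the pair $(P_1,Q_1)$.

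Apply this operation twice, interchanging the two members of each pair in between. Up to four linked pairs of polytopes with at most $M$ vertices are thereby combined into one with at most $4M^2$ vertices in each member. After $t$ rounds, where $t$ is minimal with $4^t\ge m$, we have a linked pair $(P,Q)$ in the whole space, with at most $(4M)^{2^t}$ vertices in each member.

The Minkowski sum $P+Q$ is separated. Each of its vertices is uniquely a sum $w=w_P+w_Q$ of vertices, and if $w$ and $v$ lie in a proper face, then $w_P$ is aligned with $v_Q$. Since $2^t\le2\sqrt m$, the bound follows.
\end{proof}

\begin{theorem}\label{thm:lens}
There is an absolute constant $C$ with the following property. Let $p\le e^d$, and let $L=L(p;a_1,\ldots,a_n)$ have dimension $d=2n-1\ge3$. Then:
\begin{itemize}
\item[(a)] $\frac16\sqrt{d\log p}\le\log\ct(L)\le C\sqrt{d\log p}$.
\item[(b)] $\log\Delta(L)\le C\sqrt{d\log p}$ for all but a fraction $2^{-\sqrt{n-1}}$ of the weight vectors, and for at least one lens space in each homotopy type.
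\item[(c)] $\log\Delta(L)\le C\sqrt d\,\log p$ for all weight vectors.
\end{itemize}
\end{theorem}
\begin{proof}
The lower bound follows from Theorem \ref{thm:weighted} and \eqref{eq:Lambda}. Part (c) follows from Lemmas \ref{lem:block} and \ref{lem:glue}, with each coordinate as a block.

For (b), divide the first $n-1$ coordinates into $\ell=\lceil(n-1)/k\rceil$ blocks of size at most $k$, and put $t=\lceil\ell/k\rceil$. For random weights, the probability that at least $t$ blocks are not generic is at most
$$\binom\ell t8^{-kt}\le(ek)^t8^{-kt}\le2^{-kt}\le2^{-\sqrt{n-1}},$$
because $kt\ge\max\{k,\ell\}$. If fewer than $t$ blocks are not generic, split those into single coordinates, and take the last coordinate as a block of its own. This gives at most $2\ell+1$ generic blocks. As $k\le2d$, their number is $O(d/k)$. The two lemmas now give a triangulation with $\exp(O(\sqrt{dk}))$ vertices.

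No condition was imposed on $a_n$, so the product of the weights can be prescribed. This finishes (b) and gives the upper bound in (a).
\end{proof}

\subsection{Products and flag manifolds}

\begin{corollary}\label{cor:products}
Let $L_1,\ldots,L_s$ be $d$-dimensional lens spaces with fundamental group of prime order $p\le e^d$. Then
$$\tfrac1{12}\,s\sqrt{d\log p}\le\log\ct(L_1\times\cdots\times L_s)\le Cs\sqrt{d\log p}.$$
The same bounds hold for $\Delta$ if every factor satisfies the inequality in Theorem \ref{thm:lens}(b). Likewise $\log\Delta\big((\RR P^d)^s\big)=\Theta(s\sqrt d)$ for $d\ge2$.
\end{corollary}
\begin{proof}
Apply Theorem \ref{thm:rank} to the top class, which has degree $sd$, with $S_i=S^d$ and $m=d$. For the upper bounds, a product of simplicial complexes can be triangulated on the product of their vertex sets. For $\RR P^d$ use the triangulations of \cite{FHMNV}, which have at most $2^{10\sqrt{d+1}}$ vertices.
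\end{proof}

\begin{example}
Let $F_n$ be the manifold of ordered $n$-tuples of orthogonal lines in $\RR^n$, where $n\ge3$. The lines define a map $F_n\to(\RR P^{n-1})^n$. The corresponding classes $x_i\in H^1(F_n;\ZZ_2)$ satisfy $x_1^{n-1}x_2^{n-2}\cdots x_{n-1}\ne0$ \cite{Borel}. Theorem \ref{thm:rank} with $d=\binom n2$ and $m=n-1$ gives
$$\log\ct(F_n)\ge\tfrac1{24}\,n\sqrt{(n-1)\log2}.$$
This has order $(\dim F_n)^{3/4}$, whereas the bound of \cite{FHMNV} has order $(\dim F_n)^{1/2}$.
\end{example}

\subsection{Orbit spaces of acyclic spaces}
For the quotient of a highly acyclic space by a free cyclic action, \cite{GMP2} gives a bound quadratic in the acyclicity. We obtain the following.

\begin{corollary}\label{cor:acyclic}
Let $\widetilde X\to X$ be a $G$-cover with $\widetilde H^i(\widetilde X;\ZZ_p)=0$ for $i<d$, where $d\ge2$. Then every non-trivial elementary abelian $p$-subgroup $E\le G$ gives
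$$\log\ct(X)\ge\tfrac1{17}\min\big\{d,\sqrt{d\log|E|}\big\}.$$
\end{corollary}
\begin{proof}
Write $E=\ZZ_p^s$ and $d=d_1+\cdots+d_s$ with $0\le d_i\le m:=\lceil d/s\rceil$. Let $S_i$ be the $d_i$-skeleton of the standard contractible free $\ZZ_p$-complex. By the K\"unneth formula $H^d(BE;\ZZ_p)\to H^d(S/E;\ZZ_p)$ is non-zero. The bundle $(\widetilde X\times S)/E\to S/E$ has fibre $\widetilde X$, so by the Serre spectral sequence its projection is injective on $H^d$. Now apply Theorem \ref{thm:rank}, noting that either $m=1$ or $m\le2d/s$.
\end{proof}

\subsection{Projective unitary groups}
For an odd prime $p$, the class $xy^{p-1}$ of degree $2p-1$, pulled back from $B\ZZ_p$, is non-zero in the cohomology of $PU(p)$ \cite{BB}. Theorem \ref{thm:weighted} gives
$$\log\ct(PU(p))\ge(1-o(1))\sqrt{p\log p}.$$
For comparison, the estimate in \cite{GMP2} is about $\frac83p^3$ vertices.

\subsection{Final remarks}
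Several questions remain open. We have found the constant in the exponent for the class of all spaces carrying the given cohomology class, and only for $\log d\ll\log p\ll d$. For lens spaces themselves the exponent is determined up to a constant factor. For exceptional weights, such as $(1,\ldots,1)$, our bounds on $\log\Delta$ differ by a factor $\sqrt{\log p}$, although the order of $\log\ct$ is known. For $p>e^d$ we prove a lower bound exponential in $d$, but no matching upper bound. Finally, the method needs a non-trivial cover. We do not know whether Corollary \ref{cor:products} has an analogue for products of complex projective spaces.

\begin{thebibliography}{99}

\bibitem{AAK} K. Adiprasito, S. Avvakumov, R. Karasev, \emph{A subexponential size triangulation of $\RR P^n$}, Combinatorica 42 (2022), 1--8.

\bibitem{AR} N. Alon, Y. Roichman, \emph{Random Cayley graphs and expanders}, Random Structures Algorithms 5 (1994), 271--284.

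\bibitem{AM} P. Arnoux, A. Marin, \emph{The K\"uhnel triangulation of the complex projective plane from the view point of complex crystallography, II}, Mem. Fac. Sci. Kyushu Univ. Ser. A 45 (1991), 167--244.

\bibitem{ABHK} S. Avvakumov, A. Balitskiy, A. Hubard, R. Karasev, \emph{Systolic inequalities for the number of vertices}, arXiv:2106.10429.

\bibitem{BB} P. Baum, W. Browder, \emph{The cohomology of quotients of classical groups}, Topology 3 (1965), 305--336.

\bibitem{Bjorner} A. Bj\"orner, \emph{Topological methods}, in: Handbook of Combinatorics, Elsevier, 1995, 1819--1872.

\bibitem{Borel} A. Borel, \emph{La cohomologie mod $2$ de certains espaces homog\`enes}, Comment. Math. Helv. 27 (1953), 165--197.

\bibitem{Cohen} M. M. Cohen, \emph{A Course in Simple-Homotopy Theory}, Springer, 1973.

\bibitem{FLM} T. Figiel, J. Lindenstrauss, V. Milman, \emph{The dimension of almost spherical sections of convex bodies}, Acta Math. 139 (1977), 53--94.

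\bibitem{FPP} P. Frankl, J. Pach, D. P\'alv\"olgyi, \emph{Exchange properties of finite set-systems}, SIAM J. Discrete Math. 36 (2022).

\bibitem{FHMNV} F. Frick, K. Hosseini, E. Myzelev, A. Narnapatti, A. Vasileuski, \emph{A topological Figiel--Lindenstrauss--Milman theorem and its applications}, arXiv:2609.10402.

\bibitem{GMP1} D. Govc, W. Marzantowicz, P. Pave\v si\'c, \emph{Estimates of covering type and the number of vertices of minimal triangulations}, Discrete Comput. Geom. 63 (2020), 31--48.

\bibitem{GMP2} D. Govc, W. Marzantowicz, P. Pave\v si\'c, \emph{Estimates of covering type and minimal triangulations based on category weight}, Forum Math. 34 (2022).

\bibitem{Kahle} M. Kahle, \emph{Topology of random clique complexes}, Discrete Math. 309 (2009), 1658--1671.

\bibitem{KW} M. Karoubi, C. Weibel, \emph{On the covering type of a space}, Enseign. Math. 62 (2016), 457--474.

\bibitem{Meshulam} R. Meshulam, \emph{The clique complex and hypergraph matching}, Combinatorica 21 (2001), 89--94.

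\bibitem{Rudyak} Y. Rudyak, \emph{On category weight and its applications}, Topology 38 (1999), 37--55.

\bibitem{Wasserman} A. Wasserman, \emph{Equivariant differential topology}, Topology 8 (1969), 127--150.

\end{thebibliography}

\end{document}
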